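\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\uu}{\mathbf u}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sB}{\mathsf B}
\newcommand{\bth}{\bar\theta}
\newcommand{\al}{\alpha}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

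\title[A short proof of blowup]{Finite time blowup of the 2D Boussinesq and 3D Euler equations with smooth data and boundary: a short analytic proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Hou proved with computer assistance that the 2D Boussinesq equations on the half plane and the 3D axisymmetric Euler equations in a cylinder blow up from smooth data of finite energy, and that their blowup is nearly self-similar and stable. We give a short, self-contained proof of the blowup assertion for both equations, in the same domains and symmetry classes. We do not recover near self-similarity or stability. The proof is a cascade of localized waves and uses no numerics, no Gevrey estimates and no nonlinear existence theorem. Its main new ingredient is a cycle of three waves, governed by an explicitly solvable Riccati equation, which turns an unstable layer at rest into a much steeper one.
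\end{abstract}

\maketitle

\section{Introduction}

A smooth solution of the 3D incompressible Euler equations can break down only through growth of its vorticity \cite{BKM}. The source of that growth is the stretching term on the right side of
\[
\boldsymbol\omega_t+\uu\cdot\na\boldsymbol\omega=\boldsymbol\omega\cdot\na\uu .
\]
For a long time it was not known whether this term can create a singularity from smooth data of finite energy. Luo and Hou \cite{LH} found numerical evidence for an axisymmetric singularity on the wall of a cylinder. Chen and Hou \cite{CH1,CH2} proved that it occurs, together with its analogue for the 2D Boussinesq equations. They construct an approximate self-similar profile numerically and verify its nonlinear stability with interval arithmetic.

We prove the following two theorems by hand. Both follow from Theorem \ref{thm:main} in Section \ref{sec:result}.

\begin{thm}\label{thm:B}
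There are initial data $(\theta_0,\omega_0)\in C_c^\infty$ for the 2D Boussinesq equations \eqref{eq:B} on the upper half plane, with $\theta_0$ even in $x$, $\omega_0$ odd in $x$, $\theta_0(0,y)\equiv0$ and finite energy velocity, such that $\na\theta$ becomes unbounded in finite time. One can take $\omega_0=0$.
\end{thm}

\begin{thm}\label{thm:E}
There are smooth initial data for the 3D axisymmetric Euler equations \eqref{eq:E} in the cylinder $(r,z)\in[0,1]\times\R/2\mathbb Z$ such that the vorticity becomes unbounded in finite time. The initial angular velocity $u_0^\vartheta$ is even in $z$ and supported away from the axis, and the initial angular vorticity is zero.
\end{thm}

\noindent\textbf{What is not proved.}
These are the blowup assertions of Theorems 1 and 2 of \cite{CH1}. Those theorems also assert that the blowup is nearly self-similar and stable, and Theorem 3 of \cite{CH1} quantifies this around the numerical profile. We prove neither property, so this paper falls short of the full result of \cite{CH1}. Our singularity is a different one. It forms in the interior, it depends on infinitely many tuned parameters, and we do not expect it to be stable. We know of no proof of the two remaining properties other than \cite{CH1,CH2}.

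\subsection{A framework of analysis without computer assistance}

Suppose that near one particle the fluid is almost at rest, with heavy fluid above light fluid and a density gradient of size $G$. Short waves grow there at a rate comparable to $\sqrt G$. If this lasts for many multiples of $G^{-1/2}$, a wave can start exponentially small and end large. We use three such waves to return to the same situation with a much larger $G$, and we repeat.

The difficulty is that a growing wave carries a strong shear, which would disrupt the next stage. So the last wave must come to rest at the moment when its crests are horizontal. One auxiliary wave turns these crests past the horizontal, so that buoyancy slows the last wave down. A much faster auxiliary wave turns them back at the right moment, which we find by the intermediate value theorem.

\subsection{Comparison with other cascade arguments}

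The closest earlier results concern the same equations on other domains. Chen, Hou and Xiang \cite{CHX} proved smooth unforced Boussinesq blowup on $\mathbb T^2$. Shao, Wei and Zhang \cite{SWZ} proved it for axisymmetric Euler on $\R^3$, and they report a companion result for Boussinesq on $\R^2$. The proof in \cite{SWZ} takes over 120 pages. It builds an exact solution at every stage by Newton iteration in Gevrey classes, and then expands these solutions to high order. We need neither step.

Most of our tools are borrowed.
\begin{itemize}
\item The cascade strategy is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. The waves go back to Craik and Criminale \cite{CC}. For the splitting into mean and oscillatory parts see Cheverry \cite{Chev}.
\item OpenAI \cite{OAI} (see also \cite{Z}) removed errors by a two-point problem in time, which is coercive under an upper bound on the pressure Hessian, and preserved that bound with an asymmetric wave profile. Such bounds appear earlier in the work of Brenier \cite{Br}.
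\item Alp\"oge, Buckmaster and Coiculescu \cite{ABC} treated Euler on $\mathbb T^3$ using only approximate solutions. We follow them in switching waves on with a cutoff in time, expanding to a slowly increasing finite order, and smoothing after each step.
\item The Lagrangian formulation with a free initial map, the mixed endpoint conditions, and the use of Cartesian coordinates near the axis are from \cite{SWZ}.
\item Turning a wave by an inclined shear until its vorticity vanishes is the idea of \cite{CHX}. Shooting so that its vorticity and its inclination vanish together is due to Alp\"oge and Buckmaster \cite{AB}, who achieve this with an external force.
\end{itemize}
Our contribution is the cycle of Section \ref{sec:cycle}, in which a wave does the work of that force. We also keep the density fixed in Lagrangian labels, so that the flow map is the only unknown, and we treat both geometries and their walls in one argument. We rely on \cite{SWZ} and \cite{ABC} for the contents of \cite{CHX} and \cite{AB}. The preprint \cite{Cyl}, which we know only by its title, concerns interior blowup in a cylinder. We claim no priority for any of the statements.

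\subsection{Review of literature}

Elgindi \cite{El} constructed self-similar Euler blowup with $C^{1,\al}$ velocity. Chen and Hou \cite{CH0} treated the Boussinesq and Euler equations with boundary in that class. Forced Boussinesq blowup was obtained in \cite{CLM}, and with a smooth force in \cite{AB}. For self-similar blowup of 1D models of the Hou--Luo scenario, see \cite{HL} and the references there.

\medskip
\noindent\textbf{Organization.}
Section \ref{sec:ideas} sets up the problem. Section \ref{sec:lin} inverts the linearized operator, and Section \ref{sec:wave} adds one wave to an approximate solution. Section \ref{sec:cycle} constructs the cycle, and Section \ref{sec:blowup} proves the theorems. Two standard estimates are in the Appendix.

\section{Main ideas for blowup analysis}\label{sec:ideas}

The 2D Boussinesq equations on $\{y>0\}$ are
\begin{equation}\label{eq:B}
\omega_t+\uu\cdot\na\omega=\theta_x,\qquad \theta_t+\uu\cdot\na\theta=0,\qquad \uu=(-\phi_y,\phi_x),\qquad -\Delta\phi=\omega,
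\end{equation}
with $\phi(x,0)=0$. With $D_t=\pa_t+u^r\pa_r+u^z\pa_z$, the axisymmetric Euler equations are
\begin{equation}\label{eq:E}
D_t(ru^\vartheta)=0,\qquad D_tu^r+p_r=\frac{(u^\vartheta)^2}{r},\qquad D_tu^z+p_z=0,\qquad (ru^r)_r+(ru^z)_z=0,
\end{equation}
with $u^r=0$ at $r=1$. Both are cases of
\begin{equation}\label{eq:main}
\uu_t+\uu\cdot\na\uu+\na p=-\theta\na\Phi,\qquad \theta_t+\uu\cdot\na\theta=0,\qquad \dv\uu=0,\qquad \uu\cdot\mathbf n|_{\pa\Omega}=0
\end{equation}
in a domain $\Omega$ of dimension $d$.
\begin{itemize}
\item[(B)] $\Omega$ is the half plane and $\Phi=y$. The symmetry is the reflection $x\mapsto-x$. Put $\rho=\gamma=1$.
\item[(E)] $\Omega=\{r<1\}\times\R/2\mathbb Z$, $\uu=u^re_r+u^ze_z$ and $\theta=(ru^\vartheta)^2$. The potential $\Phi(r)$ is smooth on $\R^3$ and equals $1/(2r^2)$ for $r\ge1/10$, where all our densities are supported. The symmetries are $O(2)$ and $z\mapsto-z$. In a meridian plane we use the coordinates $(x,y)=(z,1-r)$. Put $\rho(y)=1-y$ and $\gamma(y)=(1-y)^{-3}$.
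\end{itemize}
In both cases the wall is $y=0$, the volume element is a multiple of $\rho\,dx\,dy$, and $\na\Phi=\gamma e_2$ on the support of the density. We call $\{y\le1/4\}$ the \emph{collar}.

All scalars are invariant under the symmetries, and all vector fields are equivariant. In case (E), vector fields therefore have no azimuthal component, and away from the axis we identify them with planar fields. For planar vectors, $v^\perp=(-v_2,v_1)$. We often use that $A^{-T}v^\perp=(Av)^\perp/\det A$ for $2\times2$ matrices.

\subsection{Lagrangian formulation}

Write $C^iH^j=C^i([0,T];H^j(\Omega))$, where always $T\le1$. A vector field $W$ is \emph{admissible} if $W\in C^2H^j$ for all $j$, $W\cdot\mathbf n=0$ on $\pa\Omega$, and $W_t(0)=0$. We describe the flow by a map $X(t,\al)=\al+W(t,\al)$ with $W$ admissible. The particle with label $\al$ has a fixed density $\bth(\al)$. We do not require $X(0)=\id$.

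Put $F=\na X$ and
\begin{equation}\label{eq:hg}
h(X)=\int_0^1\adj(I+\varsigma\na W)\,W\,d\varsigma,\qquad g(X)=F^T\big(X_{tt}+\bth\,\na\Phi(X)\big).
\end{equation}
By the Piola identity, $\dv h=\det F-1$. On $\pa\Omega$ the field $W$ points in the $x$ direction. So $I+\varsigma\na W$ and its adjugate preserve the tangent space, and $h\cdot\mathbf n=0$.

Let $\PP$ be the $L^2$ projection onto divergence-free fields tangent to $\pa\Omega$, and let $\QQ=I-\PP$ be the projection onto gradients. Both are bounded on every $H^j$. The \emph{residual} of $X$ is
\[
\cR(X)=(\QQ h(X),\PP g(X)),\qquad \|\cR(X)\|_j=\|\QQ h\|_{C^2H^j}+\|\PP g\|_{C^0H^j}.
\]

\begin{lem}\label{lem:euler}
Suppose that $\cR(X)=0$, that $|W|\le1/10$, and that $|\na W|\le1/10$ in the collar. Then each $X(t)$ is a diffeomorphism of $\overline\Omega$, and $\uu=X_t\circ X^{-1}$, $\theta=\bth\circ X^{-1}$ solve \eqref{eq:main} with $\uu(0)=0$.
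\end{lem}

\begin{proof}
Since $\QQ h=0$, we have $\det F=1$. By the bounds on $W$, the map $X(t)$ sends the interior into the interior and $\pa\Omega$ bijectively onto itself. It is a proper local diffeomorphism, hence a covering. It has one sheet, because a boundary point has one preimage. Thus $\uu$ is divergence-free and tangent. Finally $\PP g=0$ gives $g=-\na q$, which is the momentum equation with $p=q\circ X^{-1}$.
\end{proof}

\subsection{Main blowup result}\label{sec:result}

\begin{thm}\label{thm:main}
In each of the cases \textup{(B)} and \textup{(E)} there are $T_*\in(0,1]$ and a symmetric solution of \eqref{eq:main}, with $\uu,\theta\in C^1([0,T_*);H^j(\Omega))$ for all $j$, which has the following properties.
\begin{enumerate}
\item $\uu(0)=0$ and $\theta=\Gamma^2$, where $\Gamma$ is smooth, transported by $\uu$, and compactly supported in $\{1/10<y<9/10\}$. In case \textup{(B)}, $\Gamma$ vanishes near $x=0$.
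\item There are a particle trajectory $\mathbf x(t)$ and times $t_n\uparrow T_*$ with $|\na\theta(t_n,\mathbf x(t_n))|\to\infty$.
\end{enumerate}
\end{thm}

\noindent\textbf{Constants.}
We fix, in this order, a large exponent $C_*$, a large integer $N_*$, a small number $\sigma$, a large threshold $\sM(N)$ for each $N\ge N_*$, and a number $M_0\ge\sM(N_*)$. We put $\eta=\sigma^5\le1/10$. The letter $C$, in particular in an exponent, denotes an absolute constant independent of all these choices. Other dependence is shown by subscripts.

\subsection{The approximate steady state and approximate solutions}\label{sec:states}

Fix $\chi_0\in C_c^\infty((\frac14,\frac34);[0,1])$ equal to $1$ near $\frac12$, and let $\ell=M_0^{7N_*}$. Define
\begin{equation}\label{eq:bth}
\bth=\bar c\,\chi_0(y)^2\chi_1(x)^2\big(2+\arctan(M_0(y-\tfrac12))\big).
\end{equation}
In case (E) we take $\chi_1=1$ and $\al_*=(\frac12,\frac12)$. In case (B) we take $\chi_1(x)=\chi_0(|x|/\ell)$ and $\al_*=(\frac\ell2,\frac12)$. The label $\al_*$ marks the particle at which the gradient will blow up. Since $\arctan$ is increasing, we can fix an absolute constant $\bar c>0$ such that
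\begin{equation}\label{eq:H0}
-(v\cdot\na\Phi)(v\cdot\na\bth)\le\tfrac12|v|^2\qquad\text{for all }v .
\end{equation}
The field $\bth\na\Phi$ differs from a gradient by $e_1\pa_x\int_y^1\bth\gamma\,dy'$, which vanishes in case (E). Hence
\begin{equation}\label{eq:bthbd}
|\na^j\bth|\le C_jM_0^j,\qquad \|\cR(\id)\|_j\le C_jM_0^j\ell^{-1/2}.
\end{equation}

When $F$ is invertible we define
\begin{equation}\label{eq:H}
H=-\big(F_{tt}+\na\Phi(X)\otimes\na\bth\big)F^{-1}.
\end{equation}
For an exact solution this is $\na^2p+\theta\na^2\Phi$. We also put
\[
K(X)=\max\Big\{\sup_{t,\al,|v|=1}v\cdot Hv-\tfrac12,\quad \sup|W|,\quad \sup_{\rm collar}\big(|F-I|+|F_t|+|F_{tt}|\big)\Big\}.
\]

\begin{definition}
Let $N\ge N_*$ and $M\ge\max(M_0,\sM(N))$. A map $X=\id+W$, with $W$ admissible on $[0,T]$, is an \emph{$(M,N)$-state} if
\begin{itemize}
\item[(S1)] $\|W\|_{C^2H^j}\le c_jM^{j+1}$ for all $j$, with the constants $c_j$ of Lemma \ref{lem:smooth};
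\item[(S2)] $\|\cR(X)\|_0\le M^{-3N}$;
\item[(S3)] $K(X)\le\eta-2/M$.
\end{itemize}
\end{definition}

By (S1) and \eqref{eq:bthbd}, $\|\cR(X)\|_j\le C_jM^{C(1+j)}$. Interpolating between (S2) and this bound at order $2j$ gives
\begin{equation}\label{eq:resj}
\|\cR(X)\|_j\le C_jM^{-3N/2+C(1+j)},\qquad |\det F-1|\le M^{-N}.
\end{equation}
So $F$ is invertible and (S3) makes sense. Moreover
\begin{equation}\label{eq:coef}
|F|\le CM^4,\qquad |\na^j(F,F^{-1},F_t,F_{tt},H)|\le C_jM^{C(1+j)} .
\end{equation}
We write $F_*(t)$ for the planar $2\times2$ gradient of $X$ at $\al_*$. By (S3) and \eqref{eq:resj}, $\det F_*=1+O(\eta)$.

\subsection{A model problem: plane waves}

In this subsection $F$ and $H$ are the planar blocks at a label $\al$ near $\al_*$. Fix a vector $\nu\ne0$ and put
\[
\tau=F\nu,\qquad A=\gamma(X_2)\,\nu\cdot\na\bth .
\]
Consider the displacement $k^{-1}b(t)\,\tau f(k\nu^\perp\cdot\al)$, a wave with crests parallel to $\tau$. To leading order in $k$ it replaces $F$ by $F(I+f'b\,\nu\otimes\nu^\perp)$. Define
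\begin{equation}\label{eq:amp}
\sL_\al b=(|\tau|^2b_t)_t-A\tau_2b,\qquad \kappa=2b_t\,\tau_t\cdot\tau^\perp-A\tau_1b .
\end{equation}

\begin{lem}\label{lem:plane}
Let $\sL_\al b=0$ and let $c$ be a constant. Replacing $F$ by $\tilde F=F(I+cb\,\nu\otimes\nu^\perp)$ in \eqref{eq:H} replaces $H$ by
\[
\tilde H=H-\frac{c\,\kappa}{|\tau|^2\det F}\,\tau^\perp\otimes\tau^\perp .
\]
\end{lem}

\begin{proof}
By \eqref{eq:H}, $H\tau=-\tau_{tt}-Ae_2$ and $(H-\tilde H)\tilde F=c\,\mathbf v\otimes\nu^\perp$, where
\[
\mathbf v=(b\tau)_{tt}+bH\tau=b_{tt}\tau+2b_t\tau_t-Abe_2 .
\]
Now $\mathbf v\cdot\tau=\sL_\al b=0$, $\mathbf v\cdot\tau^\perp=\kappa$, and $\tilde F^{-T}\nu^\perp=\tau^\perp/\det F$.
\end{proof}

So a wave with $\kappa\ge0$ almost preserves the upper bound on $H$, provided that $f'$ is almost nonnegative.

\subsection{The main steps in the proof of Theorem \ref{thm:main}}\leavevmode

\smallskip
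\noindent\textbf{Step 1: Linear estimate.} The upper bound on $H$ gives a right inverse of the linearized residual whose norm is polynomial in $M$ (Proposition \ref{prop:lin}).

\smallskip
\noindent\textbf{Step 2: One wave.} A solution of $\sL_{\al_*}b=0$ that starts very small and has $\kappa\ge0$ can be realized by a new state (Proposition \ref{prop:wave}).

\smallskip
\noindent\textbf{Step 3: Three waves.} They lead from one interval of rest to the next, with a larger gradient (Proposition \ref{prop:cycle}).

\smallskip
\noindent\textbf{Step 4: The limit.} Before the accumulation time of these intervals, the states converge in every Sobolev norm.

\section{Estimate of the linearized operator}\label{sec:lin}

In this section and the next, $X$ is an $(M,N)$-state and
\[
\mu=M^{C_*},\qquad k=M^N .
\]
Since $N_*$ is chosen after $C_*$, we may assume $\mu^C\le k^{1/20}$ for each of the finitely many absolute exponents $C$ below.

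We write $V=\cO(\delta)$ if $\|V\|_{C^2H^j}\le C_{j,N}\,\delta\mu^j$ for all $j$. For the second component of a residual we use $C^0H^j$ instead. Thus each derivative costs a factor $\mu$, and passing to sup norms costs $\mu^2$. Multiplication by the coefficients in \eqref{eq:coef} costs $M^C$. By \eqref{eq:resj}, $\cR(X)=\cO(k^{-1})$.

For admissible $V$ define
\[
\cA V=\big(\QQ(F^{-1}V),\ \PP F^T(V_{tt}+H^TV)\big).
\]
This is almost the derivative of $\cR$. Indeed, $Dh(X)V$ and $\adj(F)V$ are tangent fields with the same divergence, so $\QQ$ takes the same value on them. Next let $Y=X_{tt}+\bth\na\Phi(X)$. Then $(\na V)^TY=\na(V\cdot Y)-(\na Y)^TV$ and $\na Y=(\bth\na^2\Phi-H)F$. Hence $Dg(X)V$ equals $F^T(V_{tt}+H^TV)$ up to a gradient. We obtain
\begin{equation}\label{eq:DR}
D\cR(X)V=\cA V+\big(\QQ((\det F-1)F^{-1}V),\,0\big).
\end{equation}

\begin{prop}\label{prop:lin}
Let $(f_1,f_2)=\cO(\delta)$ satisfy $f_1=\QQ f_1$, $f_2=\PP f_2$, $f_1\cdot\mathbf n=0$ and $\pa_tf_1(0)=0$. There is an admissible $V=\cO(M^C\delta)$, depending linearly and continuously on $(f_1,f_2)$, with $\cA V=(f_1,f_2)$.
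\end{prop}

\begin{proof}
We look for $V=F(f_1+\xi)$ with $\QQ\xi=0$, $\xi_t(0)=0$ and $\xi(T)=0$. Such a $V$ is tangent and has $V_t(0)=0$. The equation for $\xi$ is
\begin{equation}\label{eq:xi}
-\PP F^T\big((F\xi)_{tt}+H^TF\xi\big)=\PP f,\qquad f=F^T\big((Ff_1)_{tt}+H^TFf_1\big)-f_2 .
\end{equation}

Let $\mathcal H=\{\psi\in H^1(0,T):\psi(T)=0\}$, with norm $\|\psi_t\|_{L^2}$. For each label define $\mathsf A(\al):\mathcal H^d\to(\mathcal H')^d$ by
\[
\langle\mathsf A\xi,\xi'\rangle=\int_0^T(F\xi)_t\cdot(F\xi')_t-F\xi\cdot HF\xi'\,dt .
\]
We have $v\cdot Hv\le|v|^2$, and $\int\psi^2\le\frac12\int\psi_t^2$ on $\mathcal H$. Therefore
\[
\langle\mathsf A\xi,\xi\rangle\ge\tfrac12\int_0^T|(F\xi)_t|^2\,dt\ge M^{-C}\|\xi\|_{\mathcal H}^2 .
\]
So $\sB=\mathsf A^{-1}$ exists. It is bounded by $M^C$ and coercive with constant $M^{-C}$, and $\|\na^j\sB\|\le C_jM^{C(1+j)}$. In the collar $\bth=0$, so by (S3) the bound and the coercivity constant are absolute there.

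Apply Lemma \ref{lem:ell} with $\mathcal K=\mathcal H'$, identified with its dual $\mathcal H$. It gives $\pi$ such that $\xi=\sB(f-\na\pi)$ satisfies $\QQ\xi=0$. Then $\xi$ is a weak solution of \eqref{eq:xi}, it is equivariant by uniqueness, and
\[
\|\xi_t\|_{L^2H^j}\le C_{j,N}M^C\delta\mu^j .
\]

It remains to gain time regularity. The weak equation says that $\PP F^T(F\xi)_t$ lies in $H^1(0,T;L^2)$ and vanishes at $t=0$. The operator $\PP F^TF\PP$ is invertible on the range of $\PP$ and is $C^1$ in time. Since $F_t(0)=0$, it follows that $\xi\in H^2(0,T;L^2)$ and $\xi_t(0)=0$. Now
\[
\PP(F^TF\xi_{tt})=-\PP\big(f+F^T(2F_t\xi_t+F_{tt}\xi+H^TF\xi)\big).
\]
For each $t$ this is the problem of Lemma \ref{lem:ell} with $\mathcal K=\R$ and $\sB=(F^TF)^{-1}$. This bounds $\xi_{tt}$ in $L^2H^j$, and hence $\xi_t$ in $C^0H^j$. A second application bounds $\xi_{tt}$ in $C^0H^j$. Each application costs a factor $M^C$.
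\end{proof}

\section{Adding a localized wave}\label{sec:wave}

\begin{prop}\label{prop:wave}
Let $X$ be an $(M,N)$-state on $[0,T]$, let $0\le t_0<T$, and let $M^{-10}\le|\nu|\le M^{10}$. Let $\zeta\in C^\infty(\R;[0,1])$ vanish for $t\le t_0$, with $|\zeta'|+|\zeta''|\le M^{10}$. Let $b$ be a nowhere vanishing solution of $\sL_{\al_*}b=0$ on $[t_0,T]$ such that
\begin{itemize}
\item[(i)] $|b|\le M^{10}$, $|b_t|+|b_{tt}|\le M^{10}|b|$, and $|b(t')|\le M^{10}|b(t)|$ for $t'\le t$;
\item[(ii)] $|b|\le k^{-20N}$ wherever $\zeta\ne1$;
\item[(iii)] $\kappa\ge0$ at $\al_*$.
\end{itemize}
Then there is a map $X^+$ on $[0,T]$, with $X^+-\id$ admissible, which satisfies \textup{(S1)--(S3)} with $(k^4,N+1)$ in place of $(M,N)$, and
\begin{align}
\|F_*^+-F_*(I+\zeta b\,\nu\otimes\nu^\perp)\|_{C^2[0,T]}&\le k^{-1/10},\label{eq:center}\\
\|X^+-X\|_{C^2([0,t_0];H^j)}&\le k^{-1/10}\qquad\text{for }j\le3N/N_* .\label{eq:past}
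\end{align}
If $b$ is multiplied by a parameter, within a range where the hypotheses hold, then $X^+$ depends continuously on that parameter in $C^2H^3$.
\end{prop}

\subsection{The amplitude equation near the center}

Let $D$ be the planar disc $|\al-\al_*|\le1/\mu$. On $[t_0,T]$ we use the weighted norms
\[
|\varrho|_0=\sup|\varrho/b|,\qquad |\psi|_2=|\psi|_0+|\psi_t|_0+|\psi_{tt}|_0 .
\]
The solution of $\sL_{\al_*}\psi=\varrho$ with $\psi(t_0)=\psi_t(t_0)=0$ is
\[
\psi(t)=b(t)\int_{t_0}^t\frac{1}{|\tau|^2b^2}(t')\int_{t_0}^{t'}(b\varrho)(t'')\,dt''\,dt' .
\]
By (i), $|\psi|_2\le M^C|\varrho|_0$. For $\al\in D$, the operator $\sL_\al-\sL_{\al_*}$ has norm at most $M^C/\mu$. By a Neumann series, the solution operator $\sL_\al^{-1}$ with zero data at $t_0$ has norm at most $M^C$. Differentiating in $\al$ gives $\|\na^j\sL_\al^{-1}\|\le C_jM^{C(1+j)}$. In particular $\tilde b=b-\sL_\al^{-1}\sL_\al b$ satisfies
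\begin{equation}\label{eq:btilde}
\sL_\al\tilde b=0,\qquad |\tilde b-b|_2\le M^C/\mu\qquad\text{on }D .
\end{equation}

\subsection{The mean and oscillatory equations}

A \emph{profile} is a function $U(t,\al,\vp)$ that is $2\pi$-periodic in $\vp$, has average $\langle U\rangle=0$ in $\vp$, is supported in $\al\in D$, and vanishes for $t\le t_0$. We write $U=\cO_b(\delta)$ if
\[
|\pa_t^i\na_{\al,\vp}^jU|\le C_{j,N}\,\delta\,|b(t)|\,\mu^j\qquad\text{for }i\le2\text{ and all }j,
\]
and these derivatives are continuous, also across $t=t_0$. For the second component of a residual we take only $i=0$. Let $S(\al)=\nu^\perp\cdot(\al-\al_*)$. We extend $S$ and the profiles to the images of $D$ by symmetry.

For an admissible $V$ and a vector profile $U$, put $X^\sharp=X+V+k^{-1}U$. After the substitution $\vp=kS(\al)+\mathrm{const}$, the gradient of this map is $\na_\al X^\sharp+U_\vp\otimes\na S$. Let $h^\sharp$ and $g^\sharp$ be the expressions \eqref{eq:hg} formed with this gradient, viewed as functions of $(t,\al,\vp)$. Minors are affine under a rank-one perturbation, so
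\begin{equation}\label{eq:affine}
(h^\sharp,g^\sharp)=(h,g)(X^\sharp)+J(X^\sharp)\,U_\vp .
\end{equation}
On the right side $\vp$ is only a parameter. The matrix $J(X^\sharp)$ is a polynomial in $X^\sharp-\al$, $\na_\al X^\sharp$, $X^\sharp_{tt}$, $\bth\na\Phi(X^\sharp)$ and $\na S$.

On $D$ we use the bracket $\{u,v\}=\pa_1u\,\pa_2v-\pa_2u\,\pa_1v$. For a map $Y$, the pair $(\rho\dv h(Y),\curl g(Y))$, with the planar curl, equals
\[
Z(Y)=\Big(\rho(Y_2)\{Y_1,Y_2\}-\rho(\al_2),\ \ \textstyle\sum_i\{\pa_t^2Y_i,Y_i\}+\{\bth,\Phi(Y)\}\Big).
\]
The substitution adds $k(\pa_\nu u\,v_\vp-u_\vp\,\pa_\nu v)$ to $\{u,v\}$, where $\pa_\nu=\nu\cdot\na_\al$. So $Z$ becomes $Z^\sharp=Z(X^\sharp)+\cL[X^\sharp]U$, with
\begin{equation}\label{eq:cL}
\cL[Y]U=\Big(\rho(Y_2)\,(\pa_\nu Y)^\perp\cdot U_\vp,\ \ \big(\pa_\nu Y_{tt}+\pa_\nu\bth\,\na\Phi(Y)\big)\cdot U_\vp-\pa_\nu Y\cdot U_{\vp tt}\Big).
\end{equation}
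The mean and oscillatory residuals are
\[
\cM(V,U)=(\QQ\langle h^\sharp\rangle,\PP\langle g^\sharp\rangle),\qquad \cE(V,U)=Z^\sharp-\langle Z^\sharp\rangle .
\]
The field $\langle h^\sharp\rangle$ is tangent and has zero time derivative at $t=0$. So $\cM$ is an allowed right side in Proposition \ref{prop:lin}.

Let $\cL=\cL[X]$. If $U_\vp=\psi\tau$, then \eqref{eq:cL} gives $\cL U=(0,-\sL_\al\psi)$. Given profiles $(\varrho_1,\varrho_2)$, we solve $\cL U=(\varrho_1,\varrho_2)$ by setting
\[
U_\vp=\frac{\varrho_1\,\tau^\perp}{\rho(X_2)|\tau|^2}+\psi\tau
\]
and finding $\psi$ with $\sL_\al^{-1}$. This right inverse of $\cL$ maps $\cO_b(\delta)$ to $\cO_b(M^C\delta)$.

We now define the leading wave. Fix an even $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ near $0$, and let $m=(2\pi\mu)^{-1}\int\chi$. Let $f$ be the periodic function with zero average and $f'(\vp)=(\chi(\mu\vp)-m)/(1-m)$ on $[-\pi,\pi]$. Then
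\begin{equation}\label{eq:f}
f'(0)=1,\qquad -1/\mu\le f'\le1 .
\end{equation}
Put
\[
U_0=\zeta(t)\,\tilde b(t,\al)\,\chi(\mu|\al-\al_*|)\,f(\vp)\,\tau(t,\al),\qquad \mathfrak e=\cL U_0 .
\]
Then $U_0=\cO_b(\mu)$. The first component of $\mathfrak e$ is zero. By \eqref{eq:btilde}, each term of the second contains $\zeta'$ or $\zeta''$. So (ii) gives
\begin{equation}\label{eq:cut}
|\mathfrak e|\le M^Ck^{-20N}.
\end{equation}

\subsection{Reducing the residual}

Let $V,\dot V=\cO(k^{-1/2})$ and $U,\dot U=\cO_b(\mu)$. Suppose in addition that $\dot V=\cO(\delta)$ and $\dot U=\cO_b(\delta')$. We claim that
\begin{equation}\label{eq:lip}
\begin{aligned}
\cM(V+\dot V,U+\dot U)-\cM(V,U)&=\cA\dot V+\cO\big(\mu^C(k^{-1/2}\delta+k^{-1}\delta')\big),\\
\cE(V+\dot V,U+\dot U)-\cE(V,U)&=\cL\dot U+\cO_b\big(\mu^C(\delta+k^{-1/2}\delta')\big).
\end{aligned}
\end{equation}
All expressions involved are polynomials of bounded degree in the unknowns and their derivatives, with coefficients that are smooth in $X^\sharp$. The first components contain no time derivatives, and the second contain at most two. Also $|\na^jX^\sharp|\le C_{j,N}\mu^j$ for $j\ge1$. So the Leibniz and chain rules cost only a fixed power of $\mu$, and it suffices to count powers of $k$.

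Since $X+V$ does not depend on $\vp$, we have $\langle J(X+V)U_\vp\rangle=0$. By \eqref{eq:affine} and Taylor's formula, $\cM(V,U)$ is $\cR(X+V)$ plus terms that contain both a factor $k^{-1}$ and a factor $U$, possibly differentiated. Together with \eqref{eq:DR} and $\det F-1=\cO(\mu/k)$, this gives the first line.

Similarly, $Z(X+V)$ drops out of $\cE$. So $\cE(V,U)-\cL U$ is the oscillatory part of
\[
Z(X^\sharp)-Z(X+V)+(\cL[X^\sharp]-\cL[X])U .
\]
Each term here contains a factor $U$, which supplies the weight $|b|$ and the support. It also contains a factor $V$ or $k^{-1}$. Again $U$ and $V$ may be differentiated. This gives the second line.

The same two observations show that $\cM(0,U_0)=\cO(\mu^C/k)$ and $\cE(0,U_0)-\mathfrak e=\cO_b(\mu^C/k)$. So $(V,U)=(0,U_0)$ satisfies
\begin{equation}\label{eq:iter}
\cM(V,U)=\cO(k^{-3/4}\varepsilon),\qquad \cE(V,U)-\mathfrak e=\cO_b(\varepsilon)
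\end{equation}
with $\varepsilon=k^{-1/5}$. Given \eqref{eq:iter}, solve $\cA\dot V=-\cM$ and $\cL\dot U=\mathfrak e-\cE$. Then \eqref{eq:lip} applies with $\delta=M^Ck^{-3/4}\varepsilon$ and $\delta'=M^C\varepsilon$. The new left sides of \eqref{eq:iter} are $\cO(\mu^Ck^{-1}\varepsilon)$ and $\cO_b(\mu^Ck^{-1/2}\varepsilon)$. Hence $(V+\dot V,U+\dot U)$ satisfies \eqref{eq:iter} with $k^{-1/5}\varepsilon$ in place of $\varepsilon$.

We stop after $100N$ steps. Then \eqref{eq:iter} holds with $\varepsilon=k^{-20N}$, and
\begin{equation}\label{eq:sizes}
V=\cO(k^{-1/2}),\qquad U-U_0=\cO_b(M^Ck^{-1/5}).
\end{equation}

\subsection{Proof of Proposition \ref{prop:wave}}

Put $X^a(t,\al)=X^\sharp(t,\al,kS(\al))$.

\smallskip
\noindent\textbf{The residual.}
The fields $h(X^a)-\langle h^\sharp\rangle$ and $g(X^a)-\langle g^\sharp\rangle$ are supported in the images of $D$. The divergence of the first is $\cE_1/\rho$ and the curl of the second is $\cE_2$, both evaluated at $\vp=kS$. For an equivariant field $v$ with this support,
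\[
\|\QQ v\|_{L^2}\le C\|\dv v\|_{L^2},\qquad \|\PP v\|_{L^2}\le C\|\curl v\|_{L^2}.
\]
To see this, write $\QQ v=\na\pi$ and $\PP v=\rho^{-1}\na^\perp\psi$ on $D$, pair with $v$, integrate by parts, and use the Poincar\'e inequality on $D$. By \eqref{eq:iter} and \eqref{eq:cut},
\[
\|\cR(X^a)\|_0\le C_NM^Ck^{-20N}\le k^{-19N}.
\]

\noindent\textbf{Smoothing.}
The field $W^a=X^a-\id$ is admissible. It satisfies $\|W^a\|_{C^2H^j}\le C_{j,N}k^{1+3j/2}$ and $\|W^a\|_{C^2L^2}\le k^2$. With the operator of Lemma \ref{lem:smooth}, define
\[
X^+=\id+\mathcal S_{k^2}W^a .
\]
Then $\|X^+-\id\|_{C^2H^j}\le c_jk^{2j+4}$, which gives (S1). Taking $j'$ large in that lemma gives $\|X^+-X^a\|_{C^2H^N}\le k^{-30N}$. Between these two maps, $\cR$ is Lipschitz from $C^2H^3$ with constant $k^C$. So $\|\cR(X^+)\|_0\le2k^{-19N}\le(k^4)^{-3(N+1)}$, which is (S2).

\smallskip
\noindent\textbf{The remaining bounds.}
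For $t\le t_0$ we have $X^a=X+V$. Also $\mu^j\le k^{1/5}$ for $j\le3N/N_*$, provided that $N_*\ge15C_*$. So \eqref{eq:sizes} gives \eqref{eq:past}.

By \eqref{eq:sizes} again, $|X^+-X|\le k^{-1/10}$ and
\begin{equation}\label{eq:Fplus}
\na X^+=F+\zeta\tilde b\,\chi f'\,\tau\otimes\na S+\text{error},
\end{equation}
where the error is at most $k^{-1/10}$ in $C^2([0,T];L^\infty)$. At $\al_*$ we have $\tilde b=b$ and $\chi f'=1$, so \eqref{eq:center} follows.

To prove (S3) it suffices to show that $K(X^+)\le K(X)+1/M$. The bounds on $W$ and in the collar follow from the last paragraph. So does the bound on $H^+$ outside the images of $D$, and by (ii) also where $\zeta\ne1$. At the other points we replace the coefficients in \eqref{eq:H} and \eqref{eq:Fplus} by their values at $\al_*$, keeping the number $c=\chi f'$. By \eqref{eq:coef} and \eqref{eq:btilde}, the total error in $H^+$ is at most $M^C/\mu$. In case (E) the wave term does not affect the azimuthal entry. Now Lemma \ref{lem:plane}, (iii) and \eqref{eq:f} give, for $|v|=1$,
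\[
v\cdot H^+(t,\al)v\le v\cdot H(t,\al_*)v+M^C/\mu .
\]
We take $C_*$ so large that $M^C/\mu\le1/M$. This proves (S3).

Finally, the two right inverses do not depend on $b$, and $X^+$ is obtained from $U_0$ by finitely many continuous operations. This proves the last assertion. \qed

\section{Amplification by three waves}\label{sec:cycle}

\begin{definition}
Let $X$ be a state on $[0,T]$ and let $0\le t_0<T$. Put
\[
F_0=F_*(t_0),\qquad E(t)=F_*(t)F_0^{-1},\qquad \mathbf G=\gamma(\tfrac12)\,F_0^{-T}\na\bth(\al_*).
\]
We call $[t_0,T]$ a \emph{rest interval} of \emph{strength} $G\ge1$ if
\[
|\mathbf G-Ge_2|\le\eta G,\qquad |E-I|+G^{-1/2}|E_t|\le\eta\quad\text{on }[t_0,T].
\]
Its \emph{length} is $L=\sqrt G\,(T-t_0)$.
\end{definition}

Up to the factor $\gamma(\frac12)$, $\mathbf G$ is the Eulerian density gradient at the central particle at time $t_0$.

\begin{prop}\label{prop:cycle}
Let $X$ be an $(M,N)$-state with a rest interval $[t_0,T]$ of strength $G$ and length $L\ge M^{1/(50N)}$. Put $M^+=M^{(4N)^3}$. Then there is a state $X^+$ satisfying \textup{(S1)--(S3)} with $(M^+,N+1)$. It has a rest interval $[t_0^+,T^+]\subset(t_0,T]$ of strength $G^+\ge2G$ and length $L^+\ge(M^+)^{1/(50N)}$, and
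\begin{equation}\label{eq:past3}
\|X^+-X\|_{C^2([0,t_0];H^j)}\le3M^{-N/10}\qquad\text{for }j\le3N/N_* .
\end{equation}
\end{prop}

We apply Proposition \ref{prop:wave} three times, with the same $N$ and with the parameters $M$, $M^{4N}$ and $B=M^{(4N)^2}$. Then \eqref{eq:past3} follows from \eqref{eq:past}. Each time we take $\zeta(t)=\zeta_0(\sqrt G(t-t_0))$, where $\zeta_0$ is a fixed smooth function that rises from $0$ to $1$ on $[0,1]$. We keep $F_0$ and $\mathbf G$ fixed, and we write $E_iF_0$ for the matrix $F_*$ after $i$ waves. The constants in $O(\cdot)$ are absolute.

\subsection{Rescaled equations}

Let $a\in[\log2,\log4]$ be a shooting parameter. We use the time
\[
s=a+\sigma\sqrt G\,(t-T)\in[s_0,a],\qquad s_0=a-\sigma L,
\]
and a prime denotes $\pa_s$. Let $\Sigma=\operatorname{diag}(1,\sigma)$ and $\tilde E_i=\Sigma^{-1}E_i\Sigma$. Since $\eta=\sigma^5$, we have $\tilde E_0=I+O(\sigma^3)$ in $C^1[s_0,a]$.

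Wave $i$ has the direction $\nu=F_0^{-1}(\lambda_i,\sigma)$, where
\[
\lambda_1=-\sigma,\qquad\lambda_2=1,\qquad\lambda_3=-1 .
\]
Write $b=\sigma^{-1}(\det F_0)\beta_i$ and $\tau=\Sigma w$, so that $w=\tilde E_{i-1}(\lambda_i,1)$. The coefficient in \eqref{eq:amp} is $A=\sigma Gc$ with $c=1+O(\sigma^4)$. Put
\[
P=w_1^2+\sigma^2w_2^2,\qquad R=P\beta_i'/\beta_i .
\]
Then $\sL_{\al_*}b=0$ becomes $(P\beta_i')'=cw_2\beta_i$, that is,
\begin{equation}\label{eq:ric}
R'=cw_2-R^2/P .
\end{equation}
Condition (iii) becomes
\begin{equation}\label{eq:sign}
-cw_1\beta_i+2\sigma^2\beta_i'\,(w_1w_2'-w_2w_1')\ge0 .
\end{equation}

For each wave we will check \eqref{eq:sign}, and also that
\begin{equation}\label{eq:growth}
|w|+|w'|+P^{-1}+|\beta_i'/\beta_i|\le C_\sigma,\qquad |\beta_i(\tilde s)|\le Ce^{(\tilde s-s)/5}|\beta_i(s)|\quad\text{for }\tilde s\le s .
\end{equation}
The final value $|\beta_i(a)|$ will be at most $C$ for $i=1,2$ and at most $CB$ for $i=3$. These facts imply the other hypotheses of Proposition \ref{prop:wave}. Indeed, $|F_0^{\pm1}|\le CM^4$ and $G\le CM^5$, which gives (i) and the bounds on $\nu$ and $\zeta$. Where $\zeta\ne1$ we have $|b|\le C_\sigma Be^{-\sigma L/5}$. Since $L\ge M^{1/(50N)}$ and all three frequencies are at most $M^{16N^3}$, (ii) holds once $\sM(N)$ is large.

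By \eqref{eq:center} and (ii), for $i=1,2$ we then have
\begin{equation}\label{eq:update}
\tilde E_i=\tilde E_{i-1}\big(I+\beta_i\,(\lambda_i,1)\otimes(-1,\lambda_i)\big)+O(\sigma^2)\qquad\text{in }C^1[s_0,a].
\end{equation}

\begin{lem}\label{lem:ric}
Let $\bar R'=\bar Q-\bar R^2/\bar P$ on $[s_0,a]$, where $1\le\bar P\le25$ and $|\bar R|\le2$. Suppose that $\bar R\ge1$ and $\bar P\le4$ for $s\le0$. If
\[
P=\bar P+O(\sigma),\qquad cw_2=\bar Q+O\big(\sigma+e^{(s-a)/(2\sigma)}\big),
\]
then the solution of \eqref{eq:ric} with $R(s_0)=\bar R(s_0)$ exists on $[s_0,a]$, and $R=\bar R+O(\sigma)$.
\end{lem}

\begin{proof}
The difference $\Delta=R-\bar R$ satisfies
\[
\Delta'+\frac{R+\bar R}{P}\,\Delta=O\big(\sigma+e^{(s-a)/(2\sigma)}\big).
\]
As long as $|\Delta|\le\frac12$, the coefficient of $\Delta$ is at least $\frac14$ for $s\le0$ and is bounded on $[0,a]$. The exponential has integral at most $2\sigma$. So Duhamel's formula gives $|\Delta|\le C\sigma$, and a continuity argument finishes the proof.
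\end{proof}

\subsection{The two auxiliary waves}\leavevmode

\smallskip
\noindent\textbf{The fast wave.}
For $i=1$ we have $w=(-\sigma,1)+O(\sigma^3)$ in $C^1$, and so $P=2\sigma^2(1+O(\sigma))$. Take $R(s_0)=\sqrt2\,\sigma$. Comparison with constants in \eqref{eq:ric} gives $R=\sqrt2\,\sigma(1+O(\sigma))$ throughout. We normalize $\beta_1(a)=1$ and obtain
\begin{equation}\label{eq:b1}
\frac{\beta_1}{2\sigma}\le\beta_1'\le\frac{\beta_1}{\sigma},\qquad 0<\beta_1\le e^{(s-a)/(2\sigma)} .
\end{equation}
Thus \eqref{eq:growth} holds. The left side of \eqref{eq:sign} is $(\sigma+O(\sigma^3))\beta_1>0$. So we can add this wave, and as a function of $t$ it does not depend on $a$. By \eqref{eq:update}, for any $v(s)$ bounded in $C^1$,
\begin{equation}\label{eq:E1}
\tilde E_1v=v+\beta_1\,(v_1+\sigma v_2)\,(\sigma,-1)+O(\sigma^2)\qquad\text{in }C^1 .
\end{equation}
This wave matters only in the last $O(\sigma)$ units of time, where it tilts every direction.

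\smallskip
\noindent\textbf{The slow wave.}
For $i=2$, \eqref{eq:E1} with $v=(1,1)$ gives
\[
w=(1,1-\beta_1)+O(\sigma),\qquad |w'|\le C/\sigma .
\]
Take $R(s_0)=1$. Lemma \ref{lem:ric} with $\bar P=\bar Q=\bar R=1$ gives $\beta_2'/\beta_2=1+O(\sigma)$. We normalize $\beta_2(a)=-e^a/2$. Then
\[
\beta_2=-\tfrac12e^s+O(\sigma)\qquad\text{in }C^1[s_0,a].
\]
Thus \eqref{eq:growth} holds. The left side of \eqref{eq:sign} is $(1+O(\sigma))|\beta_2|>0$, so we can add this wave. As a function of $t$, it depends on $a$ only through the factor $e^a$. Hence the resulting state depends continuously on $a$.

\subsection{The main wave and the shooting argument}

Put $z=e^s$. For $i=3$, \eqref{eq:update} gives $w=\tilde E_1v+O(\sigma^2)$ in $C^1$, with $v=(-1+2\beta_2,\,1+2\beta_2)$. By \eqref{eq:E1} and \eqref{eq:b1},
\begin{equation}\label{eq:w3}
\begin{gathered}
w_1=-(1+z)+O(\sigma),\qquad w_2=1-z+(1+z)\beta_1+O(\sigma),\\
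|w'|\le\frac C\sigma,\qquad w_2'\ge\frac{\beta_1}{4\sigma}-C .
\end{gathered}
\end{equation}
The limiting Riccati equation, with $\bar P=(1+z)^2$ and $\bar Q=1-z$, has the solution
\[
\bar R=\frac{(1+z)(3-z)}{3+z}.
\]
Indeed, both $z\,\pa_z\bar R$ and $1-z-\bar R^2/(1+z)^2$ equal $(3z-6z^2-z^3)/(3+z)^2$. Also $\bar R\ge1$ for $z\le1$, and $|\bar R|\le2$ for $z\le4$. We take $R(s_0)=\bar R(s_0)$ and $\beta_3>0$. Lemma \ref{lem:ric} gives $R=\bar R+O(\sigma)$. So $\beta_3'/\beta_3$ is bounded, and it is at least $\frac15$ for $s\le0$. This proves \eqref{eq:growth}. The left side of \eqref{eq:sign} is $(1+z+O(\sigma))\beta_3>0$.

We now choose $a$. By \eqref{eq:w3} and \eqref{eq:b1}, $w_2(\frac12)<0$ and $w_2(a)=2+O(\sigma)$. At a zero of $w_2$ in $[\frac12,a]$ we have
\[
\beta_1=\frac{z-1}{z+1}+O(\sigma)\ge\frac15 ,
\]
and therefore $w_2'>0$. So there is exactly one such zero $s_1$, and it depends continuously on $a$. By \eqref{eq:b1}, $s_1=a+O(\sigma)$. Hence $R(s_1)=\bar R(a)+O(\sigma)$. But
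\[
\bar R(\log2)=\tfrac35,\qquad \bar R(\log4)=-\tfrac57 .
\]
By the intermediate value theorem there is a value of $a$ for which
\begin{equation}\label{eq:double}
w_2(s_1)=0,\qquad \beta_3'(s_1)=0 .
\end{equation}
We fix this $a$, normalize $\beta_3(s_1)=B$, and add the third wave. The resulting state is $X^+$.

\subsection{The new rest interval}

Let $[t_0^+,T^+]$ correspond to $s_1\le s\le s_1+B^{-2/5}$. It lies in $(t_0,T]$, because $|w_2'|\le C/\sigma$ forces $a-s_1\ge\sigma/C$. We restrict $X^+$ to $[0,T^+]$.

On this interval, \eqref{eq:double} and $(P\beta_3')'=cw_2\beta_3$ give
\begin{equation}\label{eq:flat}
|\beta_3'|\le C_\sigma B(s-s_1)^2\le C_\sigma B^{1/5},\qquad |\beta_3-B|\le C_\sigma B^{-1/5}.
\end{equation}
Let $\nu_0=(-1,\sigma)$ and $\Pi=\sigma^{-1}\nu_0\otimes\nu_0^\perp$, so that $\Pi^2=0$. By \eqref{eq:center},
\[
F_*^+=E_2(I+\beta_3\Pi)F_0
\]
up to an error $B^{-N/10}$ in $C^2$. In the next two formulas this error is multiplied by at most $B^C$. It contributes less than $B^{-1}$, and we omit it.

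The relative deformation on the new interval is
\[
E^+(t)=E_2(t)\big(I+(\beta_3-B)\Pi\big)E_2(t_0^+)^{-1}.
\]
The matrices $E_2$, $E_2^{-1}$ and $E_2'$ are bounded by $C_\sigma$. So \eqref{eq:flat} gives
\[
|E^+-I|\le C_\sigma B^{-1/5},\qquad |E_t^+|\le C_\sigma B^{1/5}\sqrt G .
\]
At time $t_0^+$ we have $E_2\nu_0=\tau=(w_1,0)$, by \eqref{eq:double}. Therefore
\[
\mathbf G^+=E_2^{-T}(I-B\Pi^T)\mathbf G=E_2^{-T}\mathbf G+G^+e_2,\qquad G^+:=-\frac{B\,(\mathbf G\cdot\nu_0)\,w_1}{\sigma\det E_2}.
\]
By \eqref{eq:w3}, $G^+$ is positive and comparable to $BG$. Since $B$ is large, the inequalities that define a rest interval hold, and $G^+\ge2G$. Finally,
\[
L^+=\sigma^{-1}B^{-2/5}\sqrt{G^+/G}\ge B^{1/10}/C\ge B^{2/25}=(M^+)^{1/(50N)} .
\]
This proves Proposition \ref{prop:cycle}. \qed

\section{Finite time blowup of the 2D Boussinesq and 3D Euler equations}\label{sec:blowup}

\subsection{Proof of Theorem \ref{thm:main}}

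By \eqref{eq:H0} and \eqref{eq:bthbd}, $X_0=\id$ is an $(M_0,N_*)$-state on $[0,1]$. The whole interval is a rest interval of strength $G_0=\gamma(\frac12)\bar cM_0$ and length $\sqrt{G_0}\ge M_0^{1/(50N_*)}$.

Put $N_0=N_*$ and apply Proposition \ref{prop:cycle} repeatedly. We set $N_{n+1}=N_n+1$ if $M_{n+1}\ge\sM(N_n+1)$, and $N_{n+1}=N_n$ otherwise. With either choice the hypotheses hold again. We obtain $(M_n,N_n)$-states $X_n$ with nested rest intervals $[t_n,T_n]$ and strengths $G_n\ge2^nG_0$. Since $M_n\to\infty$, also $N_n\to\infty$. Let $T_*=\lim t_n\in(0,1]$.

Fix $n$ and $j$. For all large $i$ we have $j\le3N_i/N_*$, and \eqref{eq:past3} gives
\[
\|X_{i+1}-X_i\|_{C^2([0,t_n];H^j)}\le3M_i^{-N_i/10}.
\]
So $X_i-\id$ converges in $C^2([0,t_n];H^j)$ for all $n$ and $j$. By (S2) and (S3), the limit $X$ satisfies the hypotheses of Lemma \ref{lem:euler}. It therefore defines a solution of \eqref{eq:main} on $[0,T_*)$ with the stated regularity. By \eqref{eq:bth}, $\sqrt{\bth}$ is smooth and compactly supported. Since $|X-\id|\le1/10$, property (1) holds with $\Gamma=\sqrt{\bth}\circ X^{-1}$.

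The case $j=3$ of \eqref{eq:past3} holds at every step. Hence $|\na X-\na X_n|\le CM_n^{-N_*/10}$ at time $t_n$. Since $\na\theta\circ X=(\na X)^{-T}\na\bth$, we conclude that
\[
\gamma(\tfrac12)\,|\na\theta(t_n,X(t_n,\al_*))|\ge(1-\eta)G_n-1\longrightarrow\infty .
\]
This is property (2). \qed

\subsection{Proof of Theorems \ref{thm:B} and \ref{thm:E}}

Smooth solutions of \eqref{eq:main} in this class are unique, by the $L^2$ energy estimate for the difference of two solutions. So $T_*$ is the lifespan of the solution in Theorem \ref{thm:main}.

In case (B), $\omega=\pa_yu_1-\pa_xu_2$ and $\theta$ solve \eqref{eq:B}. We have $\omega_0=0$, and $\theta_0\in C_c^\infty$ is even in $x$ and vanishes near $x=0$. This proves Theorem \ref{thm:B}.

In case (E), put $u^\vartheta=\Gamma/r$. It is smooth, even in $z$, and supported away from the axis. Since $-\theta\na\Phi=r^{-1}(u^\vartheta)^2e_r$, we obtain a solution of \eqref{eq:E} with $u^r=u^z=0$ at $t=0$. The meridian part of its vorticity has size $|\na\Gamma|/r$. This is unbounded, because $\na\theta=2\Gamma\na\Gamma$ and $\Gamma$ is bounded. This proves Theorem \ref{thm:E}. \qed

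\appendix

\section{Lemmas for elliptic estimates and smoothing}

Write $\|v\|_{j,\mu}=\sum_{i\le j}\mu^{-i}\|\na^iv\|_{L^2(\Omega)}$.

\begin{lem}\label{lem:ell}
Let $\mathcal K$ be a real Hilbert space and let $\Lambda\ge1$. Let $\sB(\al)$ be a smooth family of operators on $\mathcal K^d$ with
\[
\langle\sB v,v\rangle\ge\Lambda^{-1}|v|^2,\qquad\|\sB\|\le\Lambda,\qquad\|\na^j\sB\|\le C_j\Lambda^j\quad(j\ge1).
\]
Suppose that in the collar the first two bounds hold with an absolute constant in place of $\Lambda$. Then for $f\in L^2(\Omega;\mathcal K^d)$ there is a unique gradient $\na\pi\in L^2(\Omega;\mathcal K^d)$ such that $\sB\na\pi-f$ is orthogonal to all gradients. If $\mu\ge\Lambda^2$ and $\mu$ is large, then
\[
\|\na\pi\|_{j,\mu}\le C_j\Lambda\|f\|_{j,\mu}\qquad\text{for all }j .
\]
\end{lem}

\begin{proof}
The Lax--Milgram theorem gives existence, uniqueness and the case $j=0$.

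Local regularity is proved by difference quotients, as for scalar equations \cite[\S6.3]{Ev}. Near the wall one flattens the boundary and takes tangential difference quotients. One then recovers the normal derivatives from the equation by inverting the normal-normal entry of $\sB$, which is coercive. None of these steps depends on the dimension of $\mathcal K$. In particular $\na\pi\in H^j$ when $f\in H^j$.

Dilate the collar by the factor $\mu$. The coefficients there have absolute ellipticity constants, and their derivatives of order $j$ are bounded by $C_j$. Summing the local estimates over unit balls gives
\[
\mu^{-j}\|\na^{j+1}\pi\|_{L^2(y\le1/8)}\le C_j\big(\|f\|_{j,\mu}+\|\na\pi\|_{L^2}\big).
\]

For the interior, let $\psi(y)$ be a fixed cutoff that vanishes near the wall and equals $1$ for $y\ge1/8$. Let $\pa^j$ be a derivative of order $j\ge1$, and put $\pi_j=\mu^{-j}\pa^j\pi$. Then $\dv(\sB\na\pi_j-f_j)=0$, where
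\[
\|f_j\|_{L^2}\le\|f\|_{j,\mu}+C_j\frac\Lambda\mu\|\na\pi\|_{j-1,\mu},\qquad \|\pi_j\|_{L^2}\le\frac1\mu\|\na\pi\|_{j-1,\mu}.
\]
Testing with $\psi^2\pi_j$ gives $\|\psi\na\pi_j\|_{L^2}\le C\Lambda\|f_j\|_{L^2}+C\Lambda^2\|\pi_j\|_{L^2}$. Since $\mu\ge\Lambda^2$, the two regions together give
\[
\|\na\pi\|_{j,\mu}\le C_j\big(\Lambda\|f\|_{j,\mu}+\|\na\pi\|_{j-1,\mu}\big).
\]
The lemma follows by induction on $j$.
\end{proof}

\begin{lem}\label{lem:smooth}
For $\Lambda\ge1$ there is a linear operator $\mathcal S_\Lambda$ on equivariant fields tangent to $\pa\Omega$, with values in the same class, such that
\[
\|\mathcal S_\Lambda W\|_{H^j}\le c_j\Lambda^{j+1}\|W\|_{L^2},\qquad \|W-\mathcal S_\Lambda W\|_{H^j}\le C_{j,j'}\Lambda^{j+1-j'}\|W\|_{H^{j'}}\quad(j'>j).
\]
The constants do not depend on $\Lambda$.
\end{lem}

\begin{proof}
Extend $W$ across the wall by an operator that is bounded on every $H^j$, $j\ge0$ \cite[Ch.~VI]{St}. Apply a smooth Fourier cutoff at frequency $\Lambda$, restrict to $\Omega$, and average over the symmetry group. The result $W'$ satisfies both estimates with $j$ in place of $j+1$ in the exponent. Now put
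\[
\mathcal S_\Lambda W=W'-\chi(4y)\,W_2'(x,0)\,e_2,
\]
with $\chi$ as in Section \ref{sec:wave}. Since $W_2'(x,0)=(W'-W)_2(x,0)$, the trace inequality bounds the last term with the loss of one derivative.
\end{proof}

\end{document}
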